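# The Cuntz semigroup of a pure C\*-algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine Cuntz comparison in every separable pure C\*-algebra, in particular in every separable $\mathcal Z$-stable one, from the K-theory and quasitraces of its ideals and subquotients. No simplicity, nuclearity or finiteness is assumed. A homomorphism between pure algebras that is an isomorphism on quasitraces and on the K-theory of ideals is an isomorphism on Cuntz semigroups. Hence $A$ is pure exactly when $\mathrm{Cu}(A)\to\mathrm{Cu}(A\otimes\mathcal Z)$ is an isomorphism, which answers a question of Schafhauser, Tikuisis and White. We also prove that pure algebras are K-stable and remain pure after tensoring with $C_0(X)$, and we compute their stable rank.

## 1. Introduction

All C\*-algebras are separable, apart from multiplier and corona algebras. An algebra $A$ is *pure* if $\mathrm{Cu}(A)$ has two properties:

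- $(k+1)x\le ky$ implies $x\le y$;
- for $x'\ll x$ and $k\ge1$ there is $y$ with $ky\le x$ and $x'\le(k+1)y$.

Every $\mathcal Z$-stable algebra is pure [Rør, APTV].

Tikuisis [Tik] computed $\mathrm{Cu}(C_0(X,A))$ for simple unital $\mathcal Z$-stable ASH algebras $A$. He presented this as a start on the problem of finding the Cuntz semigroup of general well-behaved non-simple algebras. That problem is our subject.

### Previous results

The Cuntz semigroup is known for simple $\mathcal Z$-stable and simple pure algebras [BPT, ERS, APT]. For non-simple $\mathcal Z$-stable algebras, [ERS] describes the purely non-compact classes, on which K-theory plays no role. Other computations cover particular families, such as those in [Tik, APS, ADPS].

For simple pure $A$, the map $\mathrm{Cu}(A)\to\mathrm{Cu}(A\otimes\mathcal Z)$ is an isomorphism. The non-simple case is asked in [STW, after Proposition 23; see Problem LXXVI]. For nuclear algebras it follows from the recent $\mathcal Z$-stability theorem of [OAI].

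K-stability is known for $\mathcal Z$-stable algebras [Jia, Hua]. Finite simple unital algebras have stable rank one if they are $\mathcal Z$-stable [Rør], or just pure [Lin]. Santiago [San] characterized stable rank one by index maps for certain inductive limits. Seth and Vilalta [SV] proved that $C(X,A)$ is pure when $A$ is pure and either simple or residually stably finite. They also announce work on K-stability under those hypotheses; see also [EHS].

### New results

Let $\mathcal F(A)$ be the cone of functionals on $\mathrm{Cu}(A)$, equivalently of lower semicontinuous extended 2-quasitraces. For an ideal $I$, let $\mathcal T(I)\subseteq\mathcal F(I)$ consist of the densely finite ones. Call an algebra *compact* if its primitive ideal space is compact.

Fix $a,b\in(A\otimes\mathbb K)_+$ and $\varepsilon>0$. An ideal $I$ is a *gap ideal* if, for some $\delta>0$, modulo $I$ the spectrum of $a$ misses $(\varepsilon-\delta,\varepsilon)$ and that of $b$ misses $(0,\delta)$. Then
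$$p=\chi_{[\varepsilon,\infty)}(a),\qquad q=\chi_{(0,\infty)}(b)$$
are projections over $A/I$. A gap ideal $I$ is *admissible* if $I/I'$ is compact for every gap ideal $I'\subseteq I$.

To a partial isometry $v$ from $p$ to $q$ we attach in Section 6 a *relative rank*
$$\Delta_v:\mathcal T(I)\to(-\infty,\infty].$$
It measures the rank of $b$ minus the rank of $\chi_{[\varepsilon,\infty)}(a)$, even when both are infinite.

**Theorem A.** *Let $A$ be pure.*

1. *Let $a,b\in(A\otimes\mathbb K)_+$, and let $J$ be the ideal generated by $b$. Then $a\precsim b$ if and only if for every $\varepsilon>0$ there is an admissible ideal $I\subseteq J$ such that:*
   - *$p$ and $q$ both generate $J/I$, and $[p]=[q]$ in $K_0(J/I)$;*
   - *for some partial isometry $v$ from $p$ to $q$, we have $\Delta_v>0$ on $\mathcal T(I)\setminus\{0\}$.*
2. *For a compact ideal $J$, the Murray–von Neumann classes of projections generating $J$ correspond bijectively to the elements of $K_0(J)$ that are strictly positive on $\mathcal T(J)\setminus\{0\}$.*

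The first condition in (1) guarantees that $v$ exists. The homotopy classes of such $v$ form a torsor over $K_1(J/I)$. On traces, changing $v$ changes $\Delta_v$ through the index map $K_1(J/I)\to K_0(I)$.

**Theorem B.** *Let $\varphi:A\to B$ be a \*-homomorphism between pure algebras. Suppose that $\mathcal F(B)\to\mathcal F(A)$ is bijective, and that $K_*(I)\to K_*(\overline{B\varphi(I)B})$ is bijective for every ideal $I$ of $A$. Then $\mathrm{Cu}(\varphi)$ is an isomorphism.*

*In particular, a C\*-algebra $A$ is pure if and only if $a\mapsto a\otimes1$ induces an isomorphism $\mathrm{Cu}(A)\cong\mathrm{Cu}(A\otimes\mathcal Z)$.*

Theorem B concerns isomorphisms of invariants that come from a homomorphism; we make no claim about abstract ones. Both theorems rest on the following nonstable K-theory.

**Theorem C.** *Let $A$ be pure.*

1. *An essentially unitary operator of index zero between full countably generated Hilbert $A$-modules is a compact perturbation of a unitary.*
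2. *$C_0(X,A)$ is pure for every second countable locally compact Hausdorff space $X$.*
3. *$A$ is K-stable: $\pi_d(U(1+A))\cong K_{d+1}(A)$ canonically for all $d\ge0$.*
4. *If $A$ has a nonzero unital properly infinite quotient, then $\mathrm{sr}(A)=\infty$. Otherwise $\mathrm{sr}(A)\le2$. Moreover, $\mathrm{sr}(A)=1$ if and only if every quotient of $\widetilde A$ is finite and every index map $K_1(A/I)\to K_0(I)$ vanishes.*

Finally we recover the main theorem of [Tik], without the ASH and $\mathcal Z$-stability hypotheses.

**Corollary D.** *The description of $\mathrm{Cu}(C_0(X,A))$ in [Tik, Theorem 1.1] holds for every simple, unital, exact, stably finite, pure $A$.*

Several ideas have precedents. Cancelling one small summand at a time is familiar from work of Rieffel and Blackadar. Theorem C(1) has a real rank zero analogue in [Per]. Proposition 4.3 adapts a device from [RW]. The relative rank is modelled on Breuer's index and on augmented Cuntz semigroups [RS].

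## 2. Preliminaries

### Modules

Modules are countably generated Hilbert modules, and $[E]\in\mathrm{Cu}(A)$ is the class of $E$ [CEI]. We write $\mathbb K(E,F)$ and $\mathbb L(E,F)$ for the compact and the adjointable operators. For a positive operator $a$ on $E$, put $H_a=\overline{aE}$. Embeddings preserve inner products but need not be adjointable. An embedding $j:E\to F$ induces an inclusion $j_*:\mathbb K(E)\to\mathbb K(F)$.

We use these standard facts freely.

- If submodules $E_1,\dots,E_n$ span a dense submodule of $E$, then $[E]\le\sum[E_i]$. If they are orthogonal, then $\sum[E_i]\le[E]$. Applying an adjointable operator to a submodule does not increase its class.
- If $a$ is compact and $[a]\le[F]$, then each cut-down $H_{(a-\delta)_+}$ embeds in $F$. If $a,b$ are positive adjointable operators with $\|a-b\|<\delta$, then $H_{(a-\delta)_+}$ embeds in $H_b$.
- $E\oplus\ell^2(A)\cong\ell^2(A)$. If $E$ is full, then $E^\infty\cong\ell^2(A)$ [MP].
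- (O5): if $x+z\le y$, $x'\ll x$ and $z'\ll z$, there is $c\ge z'$ with $x'+c\le y\le x+c$ [APT, Chapter 4].

For an ideal $I$, regard $\mathrm{Cu}(I)$ as a subset of $\mathrm{Cu}(A)$, with largest element $\infty_I$. An element $z\in\mathrm{Cu}(I)$ is *full* if $\infty z=\infty_I$. Write $J\Subset I$ if $J$ is generated by an element $x\ll\infty_I$. The ideal $I$ is the closure of an increasing union of such ideals.

An $I$-module $L$ is *bounded* if it embeds in $H_{(c-\delta)_+}$ for some $\delta>0$ and some compact positive operator $c$ on an $I$-module. Then $L$ embeds in every module whose class dominates $[(c-\delta/2)_+]$, and this class is $\ll\infty_I$.

### Functionals

Write $\hat x(\lambda)=\lambda(x)$ and $\lambda(E)=\lambda([E])$. The cone $\mathcal T(I)$ consists of the functionals that are finite on every $x\ll\infty_I$. All other functionals are infinite on every full element.

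The cone $\mathcal F(A)$ is compact Hausdorff. If $\lambda_i\to\lambda$ and $x'\ll x$, then [ERS, Section 4]
$$\limsup\lambda_i(x')\le\lambda(x)\le\liminf\lambda_i(x).\tag{2.1}$$

Pureness passes to ideals, quotients, Morita equivalent algebras and inductive limits [APT, APTV]. Pure algebras have *strict comparison*: if $\hat x\le\gamma\hat y$ with $\gamma<1$, then $x\le y$ [ERS, Proposition 6.2]. In particular,
$$\hat x+\hat z\le\hat y\ \text{ and }\ x\le nz\text{ for some }n\quad\Longrightarrow\quad x\le y.\tag{2.2}$$

Robert [Rob, Section 3] defines a Cu-semigroup $L(\mathcal F(A))$ of functions that depends only on the topological cone $\mathcal F(A)$. He shows that it consists of the increasing suprema of functions $\hat x/n$.

If $A$ is pure, every $f\in L(\mathcal F(A))$ is a rank. Indeed, write $f=\sup f_n$ with $f_n\ll f_{n+1}$. Almost divisibility gives $x_n$ with
$$(1-\tfrac1n)f_n\le\hat x_n\le(1-\tfrac1n)f_{n+1};$$
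see [Thi, Proposition 3.1]. By strict comparison the $x_n$ increase. Their supremum $s(f)$ has rank $f$, and $s(f)\le y$ whenever $f\le\hat y$.

Put $z/n=s(\hat z/n)$. This element generates the same ideal as $z$, and $n(z/n)\le z$.

**Lemma 2.1.** *Let $E$ be a module over a pure algebra, let $a\in\mathbb K(E)_+$, and let $z\ll\infty[a]$. There are positive contractions $e,g,g'\in\mathrm{Her}(a)$ with*
$$ge=e,\qquad gg'=0,\qquad[g]=[g'],\qquad z\ll\infty[e].$$

*Proof.* Write $[a]/2=[c]$ with $\|c\|\le1$, and choose $\delta$ with $z\ll\infty[(c-2\delta)_+]$. Embed two orthogonal copies of $H_{(c-\delta)_+}$ in $H_a$. Take a function of $c$ that is $0$ on $[0,\delta]$ and $1$ on $[2\delta,\infty)$, and let $g,g'$ be its two copies. Let $e$ be the first copy of $(c-2\delta)_+$. ∎

Because of $g'$, the operator $1-g$ has norm one in every representation in which $E$ is nonzero. In particular, $H_{1-g}$ generates the same ideal as $E$.

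**Lemma 2.2.** *Let $z\in\mathrm{Cu}(I)$ be full and let $x\ll\infty_I$. There is a compact positive contraction $g$ on an $I$-module with*
$$[g-g^2]\le z,\qquad[g]\ll\infty_I,\qquad x\le[\ker(1-g)].$$
*Hence every bounded module embeds in a bounded module $L$ such that $[L]\ll\ell\le[L]+z$ for some $\ell\ll\infty_I$.*

*Proof.* Write $z=[c]$ and choose $n,\delta$ with $x\le n[(c-\delta)_+]$. Take continuous $[0,1]$-valued functions $g_1,\dots,g_n$ that vanish near $0$, equal $1$ on $[\delta,\infty)$, and satisfy $g_ig_{i+1}=g_{i+1}$. Put $g=\bigoplus_i g_i(c)$. The functions $g_i-g_i^2$ are pairwise orthogonal, so $[g-g^2]\le z$. For the last statement take $L=H_{(g-1/2)_+}$ and $\ell=[g]$. ∎

### The index

An operator $x\in\mathbb L(E,F)$ is *essentially unitary* if $1-x^*x$ and $1-xx^*$ are compact. It then has an index in $K_0(A)$.

If the index vanishes, then $x\oplus1_{\ell^2(A)}$ is a compact perturbation of a unitary. Indeed, it defines a unitary in the stable corona algebra with trivial $K_1$-class, and such a unitary lifts after adding identity summands.

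Put $x^{[\delta]}=x\max(|x|,\delta)^{-1}$. This contraction is isometric on $H_{(|x|-\delta)_+}$. If $x$ is essentially unitary and $\delta<1$, then $y=x^{[\delta]}$ is a compact perturbation of $x$, and its *defect modules* $H_{1-y^*y}$ and $H_{1-yy^*}$ are bounded.

**Excision.** Say that submodules $M\subseteq E$ and $N\subseteq F$ *carry* $x$ if
$$xM\subseteq N,\quad x^*N\subseteq M,\quad 1-x^*x\in\mathbb K(M),\quad1-xx^*\in\mathbb K(N).$$
The two idempotents in the usual formula for the index then differ by an element of $\mathbb K(M\oplus N)$. So if $M,N$ are $I$-modules, the restrictions $M\to N$ and $EI\to FI$ have the same index in $K_0(I)$.

Furthermore, if $k\in\mathbb K(M,N)$ and $x|_M+k$ is unitary, then $x+k$ is unitary. This holds because $(x+k)^*(x+k)-1$ lies in $\mathbb K(M)$ and vanishes on $M$, and likewise for the adjoint.

## 3. Destabilization

In this section $B$ is pure. Counting ranks alone cannot show that an orthogonal complement is large, because ranks may be infinite. We therefore keep a submodule in reserve and spend part of it at each step.

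**Lemma 3.1.** *Let $Z,H$ be $B$-modules with $6[Z]\le[H]$. Let $t_1,t_2,t_3\in\mathbb L(Z,H)$, and let $c\in\mathbb K(H)_+$ satisfy $ct_i=0$ and $[Z]\ll\infty[c]$. Given a positive contraction $e\in\mathbb K(Z)$ and $\eta>0$, there are a contraction $k\in\mathbb K(Z,H)$ and $c'\in\mathrm{Her}(c)_+$ with*
$$\|k^*k-e\|<\eta,\qquad\|t_i^*k\|<\eta,\qquad c'k=0,\qquad[Z]\ll\infty[c'].$$

*Proof.* Lemma 2.1 gives $c',g,g'\in\mathrm{Her}(c)$ with $gc'=c'$ and $[Z]\ll\infty[c']$. Put $T=g+\sum t_it_i^*$ and $R=H_{(\delta^2-T)_+}$.

Since $Tg'=0$, we have $[g]=[g']\le[R]$, and hence $[Z]\le n[R]$ for some $n$. The submodules $R$, $H_g$ and $\overline{t_iZ}$ span $H$. Thus
$$6[Z]\le2[R]+3[Z].$$
If $\lambda(R)<\infty$, then $\lambda(Z)<\infty$, and so $\lambda(Z)\le\frac23\lambda(R)$. Strict comparison gives $[Z]\le[R]$.

Choose $k_0\in\mathbb K(Z,R)$ with $k_0^*k_0=(e-\delta)_+$. Then $\|k_0^*Tk_0\|\le\delta^2$, so $\|gk_0\|$ and $\|t_i^*k_0\|$ are at most $\delta$. For small $\delta$, the operator $k=(1-g)k_0$ works. ∎

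**Proposition 3.2.** *Let $F$ be a $B$-module and $c\in\mathbb K(F)_+$. Let $J$ be the ideal generated by some $x\ll\infty[c]$. Put $W=\ell^2(J)$, with inclusion $\iota:W\to F\oplus W$.*

*Let $(s_t)_{t\in[0,1]}$ be a norm-continuous path of isometries in $\iota+\mathbb K(W,F\oplus W)$ with $cs_t=0$. Then there is a continuous path $V_t\in U_0(1+\mathbb K(F\oplus W))$ such that $V_ts_t=\iota$, and $V_t=1$ whenever $s_t=\iota$.*

*Proof.* We first recall how deformations give unitaries. Let $s,s'$ be nearby adjointable isometries with compact difference and range projections $P,P'$. The unitary part of $s's^*+(1-P')(1-P)$ lies in $U_0(1+\mathbb K)$. It takes $s$ to $s'$ and fixes all vectors orthogonal to both ranges.

Now let $y_{t,r}$, for $t,r\in[0,1]$, be a continuous family of left invertible operators with compact differences, isometric for $r=0,1$. Taking polar parts and subdividing gives continuous unitaries $V_t$ with $V_ty_{t,0}=y_{t,1}$. They fix the vectors orthogonal to all the ranges, and $V_t=1$ if $y_{t,r}$ is constant in $r$.

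Choose $Z_0$ with $[Z_0]\ll[c]/6$ and $x\le\infty[Z_0]$, and put $Z=Z_0J$. Then $W\cong Z^\infty$, $6[Z]\le[F]$ and $[Z]\ll\infty[c]$.

Let $P_N$ be the projection onto $F\oplus Z^N$. For large $N$, deform $s_t$ linearly to $\iota+P_N(s_t-\iota)P_N$ and take polar parts. The result is still annihilated by $c$ and equals $\iota$ beyond the first $N$ summands. So it suffices to treat isometries $s_t:Z^N\to H=F\oplus Z^N$. We use induction on $N$.

Let $\sigma_t$ and $\sigma$ be the restrictions of $s_t$ and $\iota$ to the last copy of $Z$. Fix a small $\eta>0$. Choose a positive contraction $e\in\mathbb K(Z)$ with $\|(\sigma_t-\sigma)(1-e)\|<\eta$ for all $t$. Choose a partition $t_0<\dots<t_m$ of $[0,1]$ on whose intervals $\sigma_t$ varies by less than $\eta$.

Starting with $k^{(-1)}=0$, apply Lemma 3.1 successively to $\sigma,\sigma_{t_i},k^{(i-1)}$ to obtain $k^{(i)}$. Each time, use the element $c'$ from the preceding step in place of $c$. The final $c'$ annihilates every $k^{(i)}$ and satisfies $[Z]\ll\infty[c']$.

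On $[t_{i-1},t_i]$ put $k_t=\cos\theta\,k^{(i-1)}+\sin\theta\,k^{(i)}$, with $\theta$ running from $0$ to $\pi/2$. Then $k_t^*k_t-e$, $\sigma^*k_t$ and $\sigma_t^*k_t$ are $O(\eta)$, with absolute constants. Define
$$y_{t,r}=(1-r)\sigma_t+r\sigma+\sqrt{r(1-r)}\,k_t|\sigma_t-\sigma|.$$
Since $|(1-r)\sigma_t+r\sigma|^2=1-r(1-r)|\sigma_t-\sigma|^2$, we get $y_{t,r}^*y_{t,r}=1+O(\eta)$.

The resulting unitaries satisfy $V_t\sigma_t=\sigma$ and $V_tc'=c'$, and they equal $1$ when $s_t=\iota$. So $V_ts_t$ maps $Z^{N-1}$ into $F\oplus Z^{N-1}$ and is annihilated by $c'$. This completes the induction. ∎

## 4. Unitaries and cancellation

### Proof of Theorem C(1)

Let $B$ be pure, let $E,F$ be full, and let $x:E\to F$ be essentially unitary of index zero. We may assume $\|x\|\le1$. Below, $\pi$ ranges over the irreducible representations of $B$.

*Step 1: perturb $x$ so that it vanishes nowhere.* Put $a=x^*x(1-x^*x)$. Apply Lemma 2.1 to $a$ and $[(a-\frac18)_+]$, obtaining $e,g$. The set
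$$\Omega=\{\pi:\|\pi(1-x^*x)\|\ge\tfrac12\}$$
is compact, so some $w\ll\infty_B$ is nonzero at all its points. The modules $H_{1-g}$ and $F$ are full, so both their classes dominate $w/n$ for large $n$. A cut-down of $w/n$ that is still nonzero throughout $\Omega$ embeds in both.

This gives $y_0\in\mathbb K(H_{1-g},F)$ vanishing nowhere on $\Omega$. By compactness and lower semicontinuity, $\|\pi(y_0)\|\ge\kappa>0$ on $\Omega$. Put $y=\frac12y_0^{[\kappa]}$. Then $ye=0$, $\|y\|\le\frac12$, and $\|\pi(y)\|=\frac12$ on $\Omega$.

Suppose $\pi(x+y)=0$. Then $\pi(xe)=0$, so $\pi(ae)=0$. Since $e\in\mathrm{Her}(a)$, this gives $\pi(e)=0$, and hence $\|\pi(a)\|\le\frac18$. On the other hand, $\|\pi(x)\|\le\frac12$ forces $\pi\in\Omega$. Then $\|\pi(x)\|=\frac12$, so $\|\pi(a)\|\ge\frac3{16}$. This is a contradiction.

Thus $x+y$ vanishes nowhere. Being essentially unitary, it has norm at least $\frac12$ off a compact set of representations. So $\|\pi(x+y)\|>\delta$ for all $\pi$ and some $\delta\in(0,1)$. Replace $x$ by $(x+y)^{[\delta]}$. Now $x$ has bounded defect modules, and $x^*xc_0=c_0$ for some full $c_0\in\mathbb K(E)_+$.

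*Step 2: destabilize.* By continuity of K-theory, there is $J\Subset B$ such that the defect modules are $J$-modules and the index vanishes in $K_0(J)$. Apply Lemma 2.1 to $c_0$ and a generator of $J$, obtaining $c,g$ with $gc=c$.

The $J$-modules $M=H_{1-g}J$ and $N=H_{1-xgx^*}J$ carry $x$. Put $W=\ell^2(J)$. By Section 2 there is $k\in\mathbb K(M\oplus W,N\oplus W)$ such that
$$U=(x\oplus1)+k:E\oplus W\to F\oplus W$$
is unitary. Since $Uc=xc$, the element $xcx^*$ annihilates $U|_W$, and $[xcx^*]=[c]$. Proposition 3.2 gives $V\in1+\mathbb K$ with $VU|_W=\iota$. Hence $VU=u\oplus1$, where $u$ is unitary and $u-x$ is compact. ∎

Excision gives a relative form.

**Corollary 4.1.** *Let $I$ be a pure ideal in any C\*-algebra. Suppose that $x$ is carried by full $I$-modules $M,N$ and has index zero in $K_0(I)$. Then $x+k$ is unitary for some $k\in\mathbb K(M,N)$.*

**Proposition 4.2.** *If $B$ is pure, then $\pi_0(U(1+B))\to K_1(B)$ is bijective.*

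*Proof.* *Surjectivity.* Any class is represented by a unitary $w\in1+\mathbb K(W)$, where $W=\ell^2(J)$ and $J\Subset B$. Apply Proposition 3.2 with $F=B$, $c$ strictly positive and $s=\iota w$. Then $V(1\oplus w)=u\oplus1$, and $[u]=[w]$.

*Injectivity.* Let $u\in U(1+B)$ have trivial class. Put $a=|1-u^2|$, and apply Lemma 2.1 to $a$ and $[(a-\frac12)_+]$, obtaining $e,g$. Let $d:\mathbb T\to[0,1]$ be continuous, equal to $1$ on the closed left half circle, with $d(1)=0$. Put
$$k=(1-g)d(u)(1-g),\qquad w=\exp(\tfrac{\pi i}2k).$$

Suppose $\rho(uw)=-1$ for an irreducible representation $\rho$ of $B$. Since $we=e$, we get $\rho(ae)=0$. As before, this gives $\rho(e)=0$ and $\|\rho(a)\|\le\frac12$. But $\rho(u)=-\rho(w)^*$ has spectrum in the left half circle, so $\rho(k)=\rho(1-g)^2$ has norm one. Then $i$ lies in the spectrum of $\rho(u)$, and $\|\rho(a)\|=2$. This is a contradiction.

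So $1+uw$ is full in $\widetilde B$, and hence so is $(|1+uw|-\delta)_+$ for some $\delta>0$. Choose $f:\mathbb T\to\mathbb T$ homotopic to the identity relative to $1$, with $f(\zeta)=1$ whenever $|1+\zeta|\ge\delta$. Replace $u$ by the homotopic unitary $f(uw)$. Now $uc_0=c_0$ for a full $c_0\in B_+$. Moreover, for some $J\Subset B$ we have $u\in1+J$ and $[u]=0$ in $K_1(J)$.

Choose $c,g$ as in Step 2 above. Then $M=\overline{(1-g)J}$ is a full $J$-module, and $u-1\in\mathbb K(M)$. So there is a path of unitaries $U_t\in1+\mathbb K(M\oplus W)$ from $1$ to $u\oplus1$, where $W=\ell^2(J)$.

Apply Proposition 3.2 to $s_t=U_t\iota:W\to B\oplus W$. We have $V_0=V_1=1$ and $V_tU_t=u_t\oplus1$. The path $u_t$ joins $1$ to $u$. ∎

**Proposition 4.3 (cancellation).** *Let $A$ be any C\*-algebra. Suppose that $w'\ll w$, that $w$ generates a pure ideal, and that $w\le\infty x$ and $w\le\infty y$. If $x+w\le y+w'$, then $x\le y$.*

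*Proof.* Write $x=[a]$, $y=[F]$ and $w=[c]$. Choose $\varepsilon$ with $w'\le[(c-2\varepsilon)_+]$. Put
$$W=H_{(c-\varepsilon)_+},\qquad W'=H_{(c-2\varepsilon)_+},\qquad E=H_{(a-\delta)_+},$$
where $\delta$ is any number small enough that $[W]\le\infty[E]$. There is an embedding $j:E\oplus W\to F\oplus W'$. Let $d\in\mathbb K(W)$ be a positive contraction acting as the identity on $W'$. Then
$$s=jd^{1/2}+\iota(1-d)^{1/2}:W\to F\oplus W$$
is an adjointable isometry, $s-\iota$ is compact, and $F'=\ker s^*$ contains $jE$.

Let $I$ be the ideal generated by $W$. The unitary $F'\oplus W\to F\oplus W$ given by $(\xi,\eta)\mapsto\xi+s\eta$ has the form $x_0\oplus1$ modulo compact operators over $I$. So $x_0:F'\to F$ is carried by $F'I$ and $FI$, and it has index zero in $K_0(I)$. Both of these $I$-modules are full. By Corollary 4.1, $F'\cong F$, so $[E]\le y$. Let $\delta\to0$. ∎

## 5. The rest of Theorem C

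### Stable rank

We adjoin a new unit to $A$ in all cases. Let $x_0$ be a column over $\widetilde A$, let $0<\varepsilon<1$, and put $x=x_0^{[\varepsilon]}$. Suppose an isometry $u$ agrees with $x$ on $\ker(1-x^*x)$. Then $u((|x_0|-\varepsilon)_++\varepsilon)$ is left invertible and lies within $2\varepsilon$ of $x_0$. It is invertible if $u$ is unitary.

*Stable rank one.* The stated conditions are necessary, because stable rank one implies finiteness of quotients and lifting of invertible matrices [Rie]. Assume they hold. By density and scaling, it suffices to treat $x_0\in1+A$. Finiteness of quotients shows that $1-x^*x$ and $1-xx^*$ generate the same ideal $I$. The defect modules are therefore full $I$-modules carrying $x$. The index is $\partial[x+I]=0$, so Corollary 4.1 supplies a unitary $u$.

*Stable rank at most two.* A nonzero unital properly infinite quotient forces infinite stable rank [Rie]. Suppose there is none. Using density and the action of $GL_2(\mathbb C)$, it suffices to treat columns $x_0\in\widetilde A^2$ whose scalar part is the basis vector $e_1$. The matrix
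$$\tilde x=\big[\,x\ \ \ (1-xx^*)e_2\,\big]\in1+M_2(A)$$
has index zero. It is carried by
$$M=\overline{(1-x^*x)A}\oplus A,\qquad N=\overline{(1-xx^*)A^2}.$$
The module $M$ is full. If $N$ were not, then $\pi(xx^*)=1_2$ for some irreducible $\pi$, and $\pi(A)$ would be unital and properly infinite. So Corollary 4.1 applies. The first column of the resulting unitary is the required isometry. This proves C(4).

### Continuous functions

**Lemma 5.1.** *Let $D$ be pure and $x\in D$ a contraction. Suppose that $c_0,c_1\in D_+$ satisfy $xc_0=0=c_1x$, and that each generates an ideal containing $x$. Then some $u\in U_0(1+D)$ agrees with $x$ on $\ker(1-x^*x)$.*

*Proof.* The modules $M=\overline{(1-x^*x)D}$ and $N=\overline{(1-xx^*)D}$ are full. Indeed, they contain $c_0$ and $c_1$ respectively, and a representation killing $c_i$ kills $x$. They carry $x+(1-xx^*)(1-x^*x)$, which lies in $1+D$ and so has index zero. Corollary 4.1 gives a unitary in $1+D$ with the required agreement.

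By Proposition 4.2 for $\mathbb K(M)$, we can multiply on the right by a unitary in $1+\mathbb K(M)$ to make the $K_1$-class zero. By Proposition 4.2 for $D$, the product lies in $U_0$. ∎

**Lemma 5.2.** *Let $A$ be pure and $a,b\in C([0,1],A\otimes\mathbb K)_+$. If there is $\gamma<1$ with $\widehat{[a(t)]}\le\gamma\widehat{[b(t)]}$ for all $t$, then $a\precsim b$.*

*Proof.* Fix $\varepsilon>0$ and $t$. For large $n$, strict comparison gives $[a(t)]+[a(t)]/n\le[b(t)]$. Hence there are $y$ and $\delta>0$ with
$$[(a(t)-\varepsilon)_+]+y\le[(b(t)-\delta)_+],\qquad[(a(t)-\varepsilon)_+]\le\infty y.$$
On a small closed interval around $t$, regarding $y$ as constant, we therefore have $[(a-2\varepsilon)_+]+y\le[b]$ and $[(a-2\varepsilon)_+]\le\infty y$.

Put $a'=(a-3\varepsilon)_+$. Cutting down, we obtain a partition of $[0,1]$ and continuous functions $y_j$ and $c_j\ge0$ on its $j$-th interval such that
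$$y_j^*y_j=a',\qquad y_jy_j^*,\,c_j\in\mathrm{Her}(b),\qquad c_jy_j=0,$$
and $a'$ lies in the ideal generated by $c_j$.

Let $v_j$ be the polar part of $y_j$, and put $z_j=v_j(a'-\varepsilon)_+^{1/2}$. At the common endpoint $t_j$ of two intervals, apply Lemma 5.1 in $\mathrm{Her}(b(t_j))$ to $v_{j+1}\min(a'/\varepsilon,1)v_j^*$. This gives $u\in U_0$ with $uz_j(t_j)=z_{j+1}(t_j)$.

Lift $u$ to a unitary in $1+\mathrm{Her}(b)$ over the $j$-th interval that equals $1$ at the left endpoint. After multiplication by these lifts, the $z_j$ fit together. Hence $(a-4\varepsilon)_+\precsim b$. ∎

Lemma 5.2 shows that $\mathrm{Cu}(C([0,1],A))$ is almost unperforated. For almost divisibility, fix $a,\varepsilon,n$, and put $m=2n+5$ and $k=nm+1$. Choose a finite partition of unity $(\phi_j)$ with at most two functions nonzero at each point, and points $t_j$ with $\|a(t)-a(t_j)\|<\varepsilon/3$ on the support of $\phi_j$. Choose $c_j\in(A\otimes\mathbb K)_+$ with
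$$k[c_j]\le[(a(t_j)-\varepsilon/3)_+],\qquad[(a(t_j)-2\varepsilon/3)_+]\le(k+1)[c_j].$$
Put $c=\bigoplus_j\bigoplus_{l=1}^m(m\phi_j-l)_+\,c_j$. At each point, between $m-2$ and $m$ of the coefficients are nonzero. So
$$\frac{m-2}{k+1}\widehat{[(a(t)-\varepsilon)_+]}\le\widehat{[c(t)]}\le\frac mk\widehat{[a(t)]}.$$
Since $nm<k$ and $(n+1)(m-2)>k+1$, Lemma 5.2 gives $n[c]\le[a]$ and $[(a-\varepsilon)_+]\le(n+1)[c]$.

Thus $C([0,1],A)$ is pure. Iteration and an inductive limit handle the Hilbert cube. Passing to quotients and ideals gives C(2). Proposition 4.2 for $C_0(\mathbb R^d,A)$ then gives C(3). ∎

## 6. Relative rank and Theorem A

For now $A$ is any C\*-algebra. Fix $a,b,\varepsilon$ and a gap ideal $I$. Put $E_t=H_{(a-t)_+}$ and $F=H_b$. For $t<\varepsilon$ close to $\varepsilon$, the quotient $E_t/E_tI$ is the range of $p$. A partial isometry from $p$ to $q$ is then a unitary $v:E_t/E_tI\to F/FI$.

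A *lift* of $v$ is an embedding $j:E_t\to F\oplus L$ that induces $v$, for some such $t$ and some bounded $I$-module $L$. Its *complement* is
$$C(j)=\overline{(1-j_*f(a))(F\oplus L)}.$$
Here $f$ is any continuous $[0,1]$-valued function that vanishes on $[0,t]$ and equals $1$ exactly on $[\varepsilon,\infty)$. The complement does not depend on $f$, and increasing $t$ does not change it. It is an $I$-module orthogonal to $jE_\varepsilon$, so
$$[E_\varepsilon]+[C(j)]\le[F]+[L].\tag{6.1}$$
Define
$$\Delta_v(\lambda)=\lambda(C(j))-\lambda(L),\qquad\lambda\in\mathcal T(I).$$

**Lemma 6.1.** *Lifts exist. The function $\Delta_v$ is independent of the lift and depends only on the homotopy class of $v$.*

*Proof.* *Existence.* Take $t_0<t<\varepsilon$ in the gap, and lift $v$ to a contraction $x\in\mathbb K(E_{t_0},F)$. Put $g=(a-t)_+$, and let $d\in\mathbb K(E_{t_0})$ be a positive contraction with $dg=g$. Set
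$$e=\big(d(1-x^*x)d-\tfrac12\big)_+^{1/2},\qquad y=(xg,eg).$$
Then $L=H_e$ is a bounded $I$-module, and $\frac12g^2\le y^*y\le2g^2$. The polar part of $y$ embeds $E_t$ in $F\oplus L$ and induces $v$.

*Independence.* Adding a bounded summand to $L$ adds the same summand to the complement. So we may assume that two lifts $j,j'$ have the same domain $E_t$ and the same target $G=F\oplus L$. Choose $t<t'<\varepsilon$ and a positive contraction $d\in\mathbb K(E_t)$ acting as the identity on $E_{t'}$. For a compact contraction $x:E_t\to G$, consider the unitary
$$R(x)=\begin{pmatrix}(1-xx^*)^{1/2}&x\\-x^*&(1-x^*x)^{1/2}\end{pmatrix}$$
on $G\oplus E_t$. Then $U=R(j'd)R(jd)^*$ lies in $1+\mathbb K((G\oplus E_t)I)$, and $Uj=j'$ on $E_{t'}$. Choose $f$ vanishing on $[0,t']$, and put $h=j_*f(a)$ and $h'=j'_*f(a)$. We have $UhU^*=h'$.

Given $\eta\in(0,1)$, approximate $U$ by a unitary $U'\in1+\mathbb K(G\oplus L')$, with $L'\subseteq E_tI$ bounded, such that $\|U'hU'^*-h'\|<\eta$. Comparing $1-h$ and $1-h'$ on $G\oplus L'$ gives
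$$\big[\overline{(1-h-\eta)_+G}\big]+[L']\le[C(j')]+[L'].$$
Apply $\lambda$, cancel the finite number $\lambda(L')$, and let $\eta\to0$. This gives $\lambda(C(j))\le\lambda(C(j'))$, and symmetry gives equality.

*Homotopy.* A unitary on $F/FI$ in the identity component lifts to a unitary on $F$. Composing a lift with that unitary does not change the class of its complement. ∎

The definition is additive under direct sums and natural under homomorphisms.

**Remark.** Any unitary $w$ on $F/FI$ lifts to a contraction $y\in1+\mathbb K(F)$ whose defect modules $M=H_{1-y^*y}$ and $N=H_{1-yy^*}$ are bounded $I$-modules. The Halmos dilation of $y$ is a unitary $F\oplus N\to F\oplus M$ lifting $w$. Hence
$$\Delta_{wv}(\lambda)=\Delta_v(\lambda)-\big(\lambda(M)-\lambda(N)\big).$$
For a trace, the term in parentheses is its usual pairing with $\partial[w]\in K_0(I)$.

**Lemma 6.2.**

1. *If $j:E_t\to F$ is an embedding with $t<\varepsilon$, then the ideal generated by $C(j)$ is admissible.*
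2. *If $I$ is admissible, then the complement of any lift becomes full in $I$ after a bounded summand is added to $L$.*

*Proof.* Consider an embedding $j:E_t\to F\oplus L$, and let $I_0$ be generated by $C(j)$ and $L$. Modulo $I_0$, the compact operator $j_*f(a)$ is the identity of $F$, for every allowed $f$. So in that quotient $a$ has no spectrum in $(t,\varepsilon)$, and $b$ is invertible on $F$. Thus $I_0$ is a gap ideal.

(1) Modulo any gap ideal $I'\subseteq I_0$, the operator $1-j_*f(a)$ is a compact projection for suitable $f$. It generates $I_0/I'$, so that algebra is compact.

(2) Since $I/I_0$ is compact, $I$ is generated by $I_0$ and a bounded module $D$. Add $L\oplus D$ to $L$. ∎

**Proposition 6.3.** *Let $I$ be a pure admissible ideal contained in the ideal generated by $b$. If $\Delta_v>0$ on $\mathcal T(I)\setminus\{0\}$, then $[E_\varepsilon]+z\le[F]$ for some full $z\in\mathrm{Cu}(I)$.*

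*Proof.* Fix a lift into $F\oplus L_0$ with full complement $C_0$. For any full $z\in\mathrm{Cu}(I)$, Lemma 2.2 enlarges $L_0$ to a bounded module $L$ with
$$[L]\ll\ell\le[L]+z,\qquad\ell\ll\infty_I.\tag{6.2}$$
The complement $C$ in $F\oplus L$ contains $C_0$, so it is full.

We claim that for every $d\ll\infty_I$ there is $\eta>0$ with $\eta\hat d\le\Delta_v$ on $\mathcal T(I)$. We may assume $[L_0]\le d$. If the claim fails, there are $\lambda_m\in\mathcal T(I)$ with $\lambda_m(d)=1$ and $\Delta_v(\lambda_m)\to0$. Pass to a subnet converging to some $\lambda\in\mathcal F(I)$.

By (2.1), $\lambda(C_0)\le1$, so $\lambda\in\mathcal T(I)$. Also $\lambda(d')\ge1$ whenever $d\ll d'$, so $\lambda\ne0$. For $z,L,C$ as in (6.2),
$$\lambda(C)\le\liminf\lambda_m(C)\le\limsup\lambda_m(L)\le\lambda(\ell)\le\lambda(L)+\lambda(z).$$
Thus $\Delta_v(\lambda)\le\lambda(z)$ for every full $z$. Let $d_k\ll\infty_I$ increase to $\infty_I$. Elements of the form $z=\sum_kd_k/n_k$ are full, and we can make $\lambda(z)$ arbitrarily small. Hence $\Delta_v(\lambda)\le0$, a contradiction.

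By the claim, we can choose a full $z$ of this form with $3\hat z\le\Delta_v$. Take $L,\ell,C$ as in (6.2). Then
$$\lambda(C)\ge\lambda(L)+3\lambda(z)\ge\lambda(\ell+z)+\lambda(z)$$
on $\mathcal T(I)$. For all other functionals on $\mathrm{Cu}(I)$ we have $\lambda(C)=\infty$. By (2.2), $\ell+z\le[C]$. Now (6.1) gives
$$([E_\varepsilon]+z)+\ell\le[F]+[L],$$
and Proposition 4.3 finishes the proof. ∎

### Proof of Theorem A

(1) Sufficiency is Proposition 6.3, applied for each $\varepsilon$.

Conversely, if $a\precsim b$, choose an embedding $j:E_{\varepsilon/2}\to F$. The ideal $I\subseteq J$ generated by $C(j)$ is admissible by Lemma 6.2. Modulo $I$, the embedding induces a partial isometry $v$ from $p$ to $q$. Finally, $\Delta_v(\lambda)=\lambda(C(j))>0$ for $\lambda\neq0$, because $C(j)$ is full.

(2) We first specify the pairing of $K_0(J)$ with $\mathcal T(J)$. Write $g=[Q]-[P]$, where $P,Q$ are projections over $\widetilde J$ with the same scalar part. Define $\lambda(g)=\Delta_v(\lambda)$ for $a=P$, $b=Q$, $\varepsilon=\frac12$ and the ideal $J\subseteq\widetilde J$. Here $v$ is unique up to homotopy.

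This expression is additive, respects equivalence of projections, and vanishes when $P=Q$. So it depends only on $g$. It is natural, and it takes the value $\lambda([r])$ on the class of a projection $r$ over $J$. For traces it is the usual pairing.

Full projections clearly give strictly positive classes. Two full projections with the same class are equivalent, by Theorem C(1) applied to the zero operator between their ranges.

Now let $g=[Q]-[P]$ be strictly positive. Adding $1$ to both projections, assume that $Q$ is full in $\widetilde J$. The ideal $J$ is admissible because it is compact. Proposition 6.3 gives $[P]+z\le[Q]$ with $z$ full in $J$. By compactness, a cut-down of $z$ is still full. Hence $Q\sim P\oplus r$ for a projection $r$ dominating this cut-down. Its scalar part is zero, so $r$ is a full projection over $J$ with $[r]=g$. ∎

## 7. Proof of Theorem B

We need to lift projections to elements that fail to be projections only on a submodule of small rank.

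**Lemma 7.1.** *Let $I$ be a pure ideal of $A$, let $z\in\mathrm{Cu}(I)$ be full, and let $p$ be a projection over $A/I$. There is a compact positive operator $T$ on an $A$-module whose image modulo $I$ is a projection equivalent to $p$, and such that*
$$[(T-T^2-\tfrac3{16})_+]\le z.$$

The left side is the class of the spectral part of $T$ in $(\frac14,\frac34)$.

*Proof.* Let $\mathfrak T$ be the Toeplitz algebra. The inclusion $C(\mathbb T)\otimes\mathbb K\to C(\mathbb T)\otimes\mathfrak T$ is zero on K-theory. So the exponential map sends some projection in a matrix algebra $M_n(C(\mathbb T^2))$ to the generator of $K_1(C(\mathbb T))$.

Lift this projection to a positive contraction $h_0\in C(\mathbb T,M_n(\mathfrak T))$. Since projections lift modulo $\mathbb K$, we can arrange that $h_0(1)$ is a projection. After applying a function that is $0$ near $0$ and $1$ near $1$, the element $h_0-h_0^2\in C_0(\mathbb T\setminus\{1\})\otimes\mathbb K$ is Cuntz below $m$ copies of a strictly positive scalar function, for some $m$.

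Lift $p$ to a compact positive operator $a$ on $H=\ell^2(A)$. It defines a projection in $\mathbb L(HI)/\mathbb K(HI)$, and the exponential map identifies $K_0$ of this corona algebra with $K_1(I)$. Let $[Z]=z/(m+1)$. By Proposition 4.2, the resulting element of $K_1(I)$ is represented by a unitary $w\in1+\mathbb K(Z)$.

Substitute $w$ for the variable of $\mathbb T$ in $h_0$. This gives a positive contraction $h$ on $(Z^\infty)^n$ such that $h-h^2$ is compact and $[h-h^2]\le m[Z]$. The corona projections defined by $h$ and $a$ have the same $K_0$-class. After adding identity and zero summands they are homotopic, so they are conjugate by a unitary that lifts.

Put $W=Z^\infty$ and $G=H\oplus W\oplus W$. We have obtained a self-adjoint $k\in\mathbb K(GI)$ such that
$$S=(a\oplus1\oplus0)+k,$$
restricted to $GI$, is unitarily equivalent to $h\oplus1\oplus0$. So $S-S^2\in\mathbb K(GI)$ is positive, with class at most $m[Z]$.

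Diagonal operators $g\in\mathbb K(W)$ built as in Lemma 2.2 satisfy $[g-g^2]\le[Z]$, and they include an approximate unit. Choose one such that $d=0\oplus(1-g)\oplus0$ satisfies $\|dk\|<\frac1{16}$. Then $T=S-d$ is compact and lifts $p$, and
$$T-T^2=(S-S^2)+(d-d^2)+(kd+dk).$$
Hence $[(T-T^2-\frac3{16})_+]\le(m+1)[Z]\le z$. Replace $T$ by $T_+$. ∎

Now let $\varphi$ be as in Theorem B.

### Step 1: identifications

The idempotents of $\mathcal F(A)$ are the functionals that vanish on an ideal and are infinite elsewhere. Their addition corresponds to intersection of ideals. So $I\mapsto\varphi^{-1}(I)$ is an isomorphism of ideal lattices, whose inverse sends $I$ to $\overline{B\varphi(I)B}$. We use the same letter for corresponding ideals.

By the five lemma, $\varphi$ is an isomorphism on the K-theory of every subquotient. Every densely finite functional on a subquotient $J/I$ of $A$ comes from one on the corresponding subquotient of $B$. To see this, extend it by $\infty$ outside $\mathrm{Cu}(J)$, lift it to $\mathcal F(B)$, and restrict.

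The map $\mathcal F(B)\to\mathcal F(A)$ is a continuous bijection of compact Hausdorff cones, hence a homeomorphism. By Section 2, every element $s(f)\in\mathrm{Cu}(B)$ therefore comes from $\mathrm{Cu}(A)$.

By Theorem A(2), applied in quotients, every projection over $B/I$ is equivalent to the image of a projection over $A/I$.

### Step 2: $\mathrm{Cu}(\varphi)$ is an order embedding

Suppose $\varphi(a)\precsim\varphi(b)$, and fix $\varepsilon>0$. Theorem A gives an ideal $I$ and a partial isometry $v_B$ over $B/I$. Admissibility and the $K_0$-condition transfer to $A$ by Step 1. So there is a partial isometry $v$ from $p$ to $q$ over $A/I$.

By surjectivity in Proposition 4.2, we can multiply $v$ by a unitary in the corner of $q$ so that $\varphi(v)v_B^*$ has trivial $K_1$-class. By injectivity, $\varphi(v)$ and $v_B$ are then homotopic. Lemma 6.1, naturality and Step 1 give $\Delta_v>0$ on $\mathcal T(I)\setminus\{0\}$. Hence $a\precsim b$.

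From now on regard $\mathrm{Cu}(A)$ as a subset of $\mathrm{Cu}(B)$.

### Step 3: surjectivity

Let $b\in(B\otimes\mathbb K)_+$ and $\varepsilon>0$, and write $E_t=H_{(b-t)_+}$. It suffices to find $x\in\mathrm{Cu}(A)$ with $[E_\varepsilon]\le x\le[b]$. Applying this between successive cut-downs of $b$ exhibits $[b]$ as the supremum of an increasing sequence in $\mathrm{Cu}(A)$.

Let $r$ be the class of the spectral part of $b$ in $(0,\varepsilon)$, and let $I$ be the ideal it generates. This spectral part is the complement of the inclusion $E_t\to E_0$. So $I$ is admissible for $(b,b,\varepsilon)$, and
$$\Delta_{\mathrm{id}}=\hat r\quad\text{on }\mathcal T(I).\tag{7.1}$$
Put $z=r/5$, which lies in $\mathrm{Cu}(A)$.

The support projection of $b$ modulo $I$ is equivalent to a projection coming from $A/I$. Apply Lemma 7.1 to that projection and $z$, obtaining $T$ over $A$. Write $F_s$ for the module $H_{(T-s)_+}$ induced to $B$, and put $F=F_{1/2}$.

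By Lemma 6.1, an isomorphism $u:E_t/E_tI\to F/FI$ lifts to an embedding of $E_t$ in $F\oplus L_0$, with $L_0$ bounded. We absorb $L_0$ by replacing $T$ with $T\oplus g$, where $g$ is given by Lemma 2.2 over $A$. We now have a lift $j:E_t\to F$ of $u$. The class $w$ of the spectral part of $T$ in $(\frac14,\frac34)$ satisfies $w\le2z$ and $w\ll\infty_I$.

Apply Lemma 6.1 again, to $T$ at level $\frac12$. This gives a lift $k:F_s\to E_0\oplus L$ of $u^{-1}$, with $\frac14<s<\frac12$. Put $C=C(j)$ and $C'=C(k)$. By (6.1),
$$[E_\varepsilon]+[C]\le[F],\qquad[F]+[C']\le[b]+[L].\tag{7.2}$$

The composite $kj$ lifts the identity. The module $E_0\oplus L$ is spanned by $kF$, by $C'$, and by the image of the spectral part of $T$ in $(s,\frac34)$. Applying $1-(kj)_*f(b)$ to these three submodules gives
$$[C(kj)]\le[C]+[C']+w.\tag{7.3}$$

By Lemma 6.2(2), (7.3) and $w\ll\infty_I$, adding a bounded summand to $L$ makes $[C]+[C']$ full in $I$. Enlarge $L$ once more, using Lemma 2.2 over $A$, so that
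$$[L]\ll\ell\le[L]+z,\qquad\ell\ll\infty_I,$$
with $[L]$ and $\ell$ in $\mathrm{Cu}(A)$. Fullness, (7.2) and (7.3) remain valid.

Let $c=s(\widehat{[C']})$. Then $c\in\mathrm{Cu}(A)$ and $c\le[C']$. For $\lambda\in\mathcal T(I)$, (7.1) and (7.3) give
$$\lambda(C)+\lambda(c)+\lambda(w)\ge\lambda(L)+5\lambda(z).$$
Since $\lambda(w)$ is finite and at most $2\lambda(z)$, it follows that $\lambda([C]+c)\ge\lambda(\ell+z)+\lambda(z)$. By fullness and (2.2), $\ell+z\le[C]+c$. Put $y=[F]+c\in\mathrm{Cu}(A)$. Then (7.2) yields
$$[E_\varepsilon]+z+\ell\le y\le[b]+[L].$$

In $\mathrm{Cu}(A)$, choose $[L]\ll\ell_1\ll\ell_2\ll\ell$, and choose $z'\ll z$ with $\ell\le\infty z'$. By (O5) there is $x\in\mathrm{Cu}(A)$ with $z'\le x$ and $x+\ell_1\le y\le x+\ell_2$. Thus
$$x+\ell_1\le[b]+[L],\qquad([E_\varepsilon]+z)+\ell\le x+\ell_2.$$
Proposition 4.3 applies to both inequalities. It gives $[E_\varepsilon]\le x\le[b]$.

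### Step 4: the map $A\to A\otimes\mathcal Z$

The algebra $A\otimes\mathcal Z$ is pure, so an isomorphism of Cuntz semigroups forces $A$ to be pure.

Conversely, let $A$ be pure. Each map $I\to I\otimes\mathcal Z$ is an isomorphism on K-theory [JS]. Let $\mathcal Q$ be the universal UHF algebra. For every $D$, the map $\mathcal F(D\otimes\mathcal Q)\to\mathcal F(D)$ is bijective, because this holds for matrix amplifications and $\mathcal F$ turns inductive limits into inverse limits [ERS].

Apply this to $D=A\otimes\mathcal Z$ and to $D=A$, using $\mathcal Z\otimes\mathcal Q\cong\mathcal Q$. It follows that $\mathcal F(A\otimes\mathcal Z)\to\mathcal F(A)$ is bijective. The first part of the theorem now applies. ∎

## 8. Proof of Corollary D

Let $A$ be simple, unital, exact, stably finite and pure, with tracial state space $T_1(A)$. We recall three facts [BC, BPT, APT].

- A class $[a]$ is compact exactly when $a$ has a spectral gap at $0$.
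- A non-compact class $x$ satisfies $x\le y$ whenever $\hat x\le\hat y$.
- If $x$ is compact and $x<y$, then $\hat x<\hat y$ everywhere on $T_1(A)$.

A *datum* in the sense of [Tik] has two parts. The first is a $\ll$-lower semicontinuous function $f:X\to\mathrm{Cu}(A)$. The second gives, for each $[p]\in V(A)$, a continuous field $q_{[p]}$ of projections of class $[p]$ on $X_{[p]}=f^{-1}([p])$, up to equivalence on compact subsets. One datum is below another if the functions are ordered pointwise and, for each $[p]$, the fields are equivalent on compact subsets of their common domain.

Every Cuntz class of $C_0(X,A)$ has a datum, and this assignment is additive and order preserving [Tik, Section 3]. We show that it is an order isomorphism.

### Comparison

Suppose the datum of $a$ is below that of $b$, and fix $\varepsilon>0$. Let $Y$ be the set of $t$ such that $a(t)$ has no spectrum in $(0,\varepsilon)$ and $[a(t)]=[b(t)]$. The first condition is closed, and where it holds, $[a(t)]$ is compact and locally constant. So $Y$ is closed by [Tik, Remark 3.2].

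Over $Y$, the projection $p$ has compact open support. By [Tik, Proposition 3.3], $b|_Y$ has a spectral gap at $0$. Hence $I=C_0(X\setminus Y,A)$ is a gap ideal, and it is contained in the ideal generated by $b$. The hypothesis gives a partial isometry $v$ from $p$ to $q$ over $Y$.

A smaller gap ideal corresponds to a closed set $Y'\supseteq Y$. Then $Y'\setminus Y=\{t\in Y':[p(t)]\ne[q(t)]\}$ is compact. So $I$ is admissible.

Take a lift $j$ of $v$. For $t\notin Y$ and $\tau\in T_1(A)$,
$$d_\tau(C(j)(t))-d_\tau(L(t))=d_\tau(b(t))-\tau\big(\chi_{[\varepsilon,\infty)}(a(t))\big)>0.$$
By exactness, every nonzero element of $\mathcal T(I)$ is a trace. It is therefore an integral of such fibre traces against a nonzero Radon measure on $X\setminus Y$. So $\Delta_v>0$, and Theorem A gives $a\precsim b$.

### Realization

Fix a datum. By Theorems B and C(2), applied to $X$ and its compact subsets, it suffices to realize it over $A\otimes\mathcal Z$. Fix $h\in\mathcal Z_+$ with spectrum $[0,1]$ and Lebesgue spectral measure [Rør, Theorem 2.1].

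Call $Y$ *good* if it is a finite union of compact subsets of sets $X_{[p]}$ with $p\ne0$. Each $X_{[p]}$ is closed in the open set $\{f\ge[p]\}$. So we can choose disjoint compact neighbourhoods $N_{[p]}\subseteq\{f\ge[p]\}$ of the nonempty sets $Y\cap X_{[p]}$, and a projection field $q$ on their union $N$, with the following properties. On $N_{[p]}$ it has class $[p]$, and on $N_{[p]}\cap X_{[p]}$ it equals $q_{[p]}$. The set $Y'=\bigcup(N_{[p]}\cap X_{[p]})$ is good.

Take continuous $\psi,\theta:X\to[0,1]$ supported in the interior of $N$, with $\theta>0$ on $Y$ and $\psi=1$ wherever $\theta>0$. The element
$$e=q\otimes\big((\psi-h)_++\theta\big)$$
has rank $\psi(t)\tau(q(t))$ at $(t,\tau)$. Where $\theta>0$ its support is $q\otimes1$. Elsewhere its class is zero or non-compact.

The remaining rank
$$g(t,\tau)=\widehat{f(t)}(\tau)-\psi(t)\tau(q(t))$$
is lower semicontinuous, and it is affine in $\tau$. It is strictly positive for $t$ in an open set $U$, and zero otherwise. We claim that $g(t,\tau)=\sum_n\tau(c_n(t))$ for positive contractions $c_n\in C_0(U,A)$.

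By partitions of unity, the continuous functions strictly below $g$ on $U\times T_1(A)$ that are affine in $\tau$ form an upward directed family with supremum $g$. So on $U$, the function $g$ is a countable sum of continuous strictly positive functions $\alpha$ of this kind. For each $\alpha$, [BPT, Corollary 3.10] and a partition of unity give a continuous $c:U\to A_+$ with $\alpha/2<\tau(c)<\alpha$. Iterating on the remainder and splitting into compactly supported contractions proves the claim.

Now put
$$z_Y=[e]+\sum_n[(c_n\otimes1-1\otimes h)_+].$$
The $n$-th summand has rank $\tau(c_n(t))$ and is pointwise zero or non-compact. So $z_Y(t)$ has the same rank as $f(t)$. It is compact and nonzero only where $\theta(t)>0$ and $g(t,\cdot)=0$. Such points lie in $Y'$, and there $z_Y$ is given by $q$. Hence the datum of $z_Y$ is below the given one and agrees with it over $Y$.

Choose good sets with $Y_{n+1}\supseteq Y_n'$ that eventually contain every compact subset of every $X_{[p]}$ with $p\neq0$. This is possible because $V(A)$ is countable. By the comparison part, the classes $z_{Y_n}$ increase. Their supremum has the given datum. ∎

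## References

- [ADPS] R. Antoine, M. Dadarlat, F. Perera, L. Santiago, *Recovering the Elliott invariant from the Cuntz semigroup*, Trans. Amer. Math. Soc. 366 (2014).
- [APS] R. Antoine, F. Perera, L. Santiago, *Pullbacks, C(X)-algebras, and their Cuntz semigroup*, arXiv:1101.4776.
- [APT] R. Antoine, F. Perera, H. Thiel, *Tensor products and regularity properties of Cuntz semigroups*, Mem. Amer. Math. Soc. 251 (2018).
- [APTV] R. Antoine, F. Perera, H. Thiel, E. Vilalta, *Pure C\*-algebras*, arXiv:2406.11052.
- [BC] N. Brown, A. Ciuperca, *Isomorphism of Hilbert modules over stably finite C\*-algebras*, J. Funct. Anal. 257 (2009).
- [BPT] N. Brown, F. Perera, A. Toms, *The Cuntz semigroup, the Elliott conjecture, and dimension functions on C\*-algebras*, J. Reine Angew. Math. 621 (2008).
- [CEI] K. Coward, G. Elliott, C. Ivanescu, *The Cuntz semigroup as an invariant for C\*-algebras*, J. Reine Angew. Math. 623 (2008).
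- [EHS] S. Evington, S. Hua, C. Schafhauser, A. Seth, A. Tikuisis, S. White, *Regular simple nuclear C\*-algebras*, arXiv:2610.09390.
- [ERS] G. Elliott, L. Robert, L. Santiago, *The cone of lower semicontinuous traces on a C\*-algebra*, Amer. J. Math. 133 (2011).
- [Hua] S. Hua, *K-stability of $\mathcal Z$-stable C\*-algebras*, Internat. J. Math.
- [Jia] X. Jiang, *Nonstable K-theory for $\mathcal Z$-stable C\*-algebras*, arXiv:math/9707228.
- [JS] X. Jiang, H. Su, *On a simple unital projectionless C\*-algebra*, Amer. J. Math. 121 (1999).
- [Lin] H. Lin, *Strict comparison and stable rank one*, J. Funct. Anal. (2025).
- [MP] J. Mingo, W. Phillips, *Equivariant triviality theorems for Hilbert C\*-modules*, Proc. Amer. Math. Soc. 91 (1984).
- [OAI] OpenAI, *Cuntz comparison and Jiang–Su absorption*, preprint, September 2026, github.com/openai/math.
- [Per] F. Perera, *Lifting units modulo exchange ideals and C\*-algebras with real rank zero*, arXiv:math/9906181.
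- [Rie] M. Rieffel, *Dimension and stable rank in the K-theory of C\*-algebras*, Proc. London Math. Soc. 46 (1983).
- [Rob] L. Robert, *The cone of functionals on the Cuntz semigroup*, Math. Scand. 113 (2013).
- [RS] L. Robert, L. Santiago, *A revised augmented Cuntz semigroup*, arXiv:1904.03690.
- [Rør] M. Rørdam, *The stable and the real rank of $\mathcal Z$-absorbing C\*-algebras*, Internat. J. Math. 15 (2004).
- [RW] M. Rørdam, W. Winter, *The Jiang–Su algebra revisited*, J. Reine Angew. Math. 642 (2010).
- [San] L. Santiago, *Reduction of the dimension of nuclear C\*-algebras*, arXiv:1211.7159.
- [STW] C. Schafhauser, A. Tikuisis, S. White, *Nuclear C\*-algebras: 99 problems*, arXiv:2506.10902.
- [SV] A. Seth, E. Vilalta, *Continuous functions over a pure C\*-algebra*, arXiv:2602.14809.
- [Thi] H. Thiel, *Ranks of operators and pureness of C\*-algebras*, arXiv:2610.06761.
- [Tik] A. Tikuisis, *The Cuntz semigroup of continuous functions into certain simple C\*-algebras*, arXiv:1007.2927.
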